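# Harmonic morphisms between spheres are Hopf maps: algebraicity and rigidity on compact homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the harmonic morphisms between round spheres in all dimensions, with no hypothesis on critical points, fibres or polynomiality. More generally, a harmonic morphism from a compact homogeneous space with finite fundamental group to a symmetric space of dimension at least three has constant dilation. We also determine all harmonic morphisms to surfaces from compact semisimple Lie groups with bi-invariant metrics. On these groups, the method of eigenfamilies produces every meromorphic harmonic morphism.

## 1. Introduction

A *harmonic morphism* is a map between Riemannian manifolds that pulls back local harmonic functions to harmonic functions. Write $\kappa(f,g)=\langle\nabla f,\nabla g\rangle$, extended complex bilinearly. A complex function $\phi$ is a harmonic morphism exactly when $\Delta\phi=\kappa(\phi,\phi)=0$. Its regular fibres are then minimal [BE].

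An *eigenfamily* is a set of functions with $\Delta p=\lambda p$ and $\kappa(p,q)=\mu pq$ for fixed constants $\lambda,\mu$. Quotients of its members are harmonic morphisms [GSa]. Gudmundsson, Svensson and Ville [GSV] used such quotients $P/Q$ to construct compact minimal submanifolds of compact Lie groups. The map $[P:Q]$ is defined off the base locus $\{P=Q=0\}$, which is empty in their example on $SU(2)$. This raises two questions. How much does the method miss? Which harmonic morphisms are defined everywhere?

### Previous results

Local complex-valued harmonic morphisms exist on all irreducible symmetric spaces [GSv, Bu] and on all isotropy irreducible spaces [GM]. Global eigenfamilies are studied in [Ri, RS]. For maps defined on a whole sphere, the best results I know are the following.

- Baird and Wood [BW1] proved that a harmonic morphism from $S^3$ to a surface factors through a Hopf map.
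- There is no non-constant harmonic morphism from $S^4$ to a surface (Wood [Wo], Ville [Vi]) or to $S^3$ (Pantilie and Wood [PW]).
- Bryant [Br] classified harmonic morphisms with one-dimensional fibres on space forms of dimension at least four.
- Eells and Yiu [EY] proved that harmonic morphisms $S^m\to S^n$, $m>n$, are Hopf maps *provided that* they are given by harmonic homogeneous polynomials of one degree.

In flat space, harmonic morphisms $\mathbb R^m\to\mathbb R^n$ with $n\ge3$ are polynomial [ABB].

### New results

All manifolds are connected.

**Theorem A.** *Let $m>n\ge2$. Let $\phi$ be a non-constant harmonic morphism from the round sphere $S^m$ to $S^n$, or to any simply connected symmetric space of dimension $n$.*

1. *If $n\ge3$, then up to isometries and scaling $\phi$ is one of the Hopf fibrations $S^{2d+1}\to\mathbb CP^d$, $S^{4d+3}\to\mathbb HP^d$, $S^{15}\to S^8$.*
2. *If $n=2$, then $m=3$ and $\phi$ is a Hopf fibration followed by a rational map.*

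This follows from two more general theorems.

**Theorem B.** *Let $M$ be a compact homogeneous Riemannian manifold with finite fundamental group, and let $N$ be a symmetric space of dimension at least $3$. Every non-constant harmonic morphism $M\to N$ is, after a constant rescaling of $N$, a Riemannian submersion with minimal fibres.*

**Theorem C.** *Let $G$ be a compact simply connected Lie group with a bi-invariant metric. The non-constant harmonic morphisms $G\to\mathbb CP^1$ are exactly the maps*
$$\phi(g)=R_0\circ g_1^{\pm1}\circ R_1\circ g_2^{\pm1}\circ\cdots\circ R_{k-1}\circ g_k^{\pm1}(o).\tag{1}$$
*Here $k\geq1$, and $g_1,\dots,g_k$ are the components of $g$ in distinct simple factors isomorphic to $SU(2)$, acting by Möbius transformations. The $R_j$ are non-constant rational maps and $o\in\mathbb CP^1$.*

In particular, a normal homogeneous space of a compact simple group of rank at least two has no non-constant harmonic morphism to any surface. Among simply connected irreducible compact symmetric spaces, only $S^2$ and $S^3$ have one. On a simple group of rank at least two, the base locus in [GSV] is therefore never empty.

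Call $\phi$ a *meromorphic harmonic morphism* if it is a quotient of two complex-valued real-analytic functions and is a harmonic morphism where the denominator is non-zero. This class contains the quotients of eigenfamilies. By stereographic projection it also contains all non-constant harmonic morphisms to $\mathbb CP^1$.

**Theorem D.** *Let $\phi$ be a non-constant meromorphic harmonic morphism on a compact simply connected Lie group with a left-invariant metric. Then $\phi=P/Q$, where $P,Q$ are coprime matrix coefficients of finite-dimensional representations. If the metric is bi-invariant, then $\{P,Q\}$ is an eigenfamily.*

All these results rest on an algebraicity theorem for the equation $\Delta\log P=c$, written in Hirota's bilinear form.

**Theorem E.** *Let $G$ be a compact simply connected Lie group with a left-invariant metric, and let $c\in\mathbb C$. Every real-analytic solution $P:G\to\mathbb C$ of*
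$$P\Delta P-\kappa(P,P)=cP^2\tag{H}$$
*is a matrix coefficient of a finite-dimensional representation.*

Algebraicity fails on tori, as the Weierstrass function shows. Theorem B needs a hypothesis on $N$. Indeed, a free isometric circle action with orbits of varying length gives a harmonic morphism of non-constant dilation after a conformal change of the quotient metric [Br]. We do not treat non-symmetric targets of dimension at least three.

## 2. Preliminaries

We use the following facts from [BW2]. A harmonic morphism $\phi:M\to N^n$ satisfies
$$\Delta(f\circ\phi)=\Lambda\,(\Delta f)\circ\phi,\qquad \kappa(f\circ\phi,g\circ\phi)=\Lambda\,\kappa(f,g)\circ\phi,\tag{2}$$
where $\Lambda=|d\phi|^2/n$ is the square of the dilation. It is real-analytic if the metrics are, and it is open if non-constant. For $n=2$ the notion depends only on the conformal structure of $N$. A Riemannian submersion is a harmonic morphism exactly when its fibres are minimal.

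If $M$ is as in Theorem B, a compact simply connected group $G$ acts transitively on it by isometries. For a suitable left-invariant metric, $G\to M$ is a Riemannian submersion with totally geodesic fibres. That metric can be taken bi-invariant if $M$ is normal homogeneous. So we may work on $G$. A non-constant harmonic morphism $G\to N$ lifts to the universal cover of $N$. The lift is open, hence onto, so this cover is compact.

From now on $G$ is compact and simply connected, of dimension $m\ge3$. Then $[\mathfrak g,\mathfrak g]=\mathfrak g$ and $H^1(G;\mathbb Z)=H^2(G;\mathbb Z)=0$. The ring $\mathcal R$ of matrix coefficients is the coordinate ring of the complexification $G_{\mathbb C}$. It is a unique factorization domain whose units are constant.

For a left-invariant orthonormal frame $X_j$,
$$\Delta=\sum X_j^2,\qquad\kappa(f,g)=\sum X_jf\,X_jg.$$
Both operators extend holomorphically to $G_{\mathbb C}$.

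Fix an $\mathrm{Ad}$-invariant inner product on $\mathfrak g$, equal to the given metric when that is bi-invariant. Using the polar decomposition, put
$$r(k\exp iY)=|Y|\quad(k\in G,\ Y\in\mathfrak g),\qquad T_\rho=\{r<\rho\}.$$
The function $r$ is proper and invariant under $G\times G$. Off $G$ it is smooth and has no critical points. Let $\mathcal R_\ell\subset\mathcal R$ be spanned by the coefficients of the irreducible representations whose highest weight has length at most $\ell$.

**Lemma 2.1.** *If $P$ is holomorphic on $G_{\mathbb C}$ and $|P|\le Ce^{\ell r}$, then $P\in\mathcal R_\ell$.*

*Proof.* Let $\pi$ be irreducible with highest weight $\nu$. By analytic continuation from $G$,
$$\int_GP(zk)\pi(k^{-1})\,dk=\hat P(\pi)\pi(z).$$
Let $e$ be a highest weight vector for any choice of maximal torus and positive roots. There is a unit vector $Y$ with $\pi(\exp itY)e=e^{t|\nu|}e$. If $|\nu|>\ell$, letting $t\to\infty$ gives $\hat P(\pi)e=0$. Such vectors $e$ span the representation, so $\hat P(\pi)=0$. ∎

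## 3. Solutions of (H) are entire

A complex hypersurface is *characteristic* if its conormal is $\kappa$-null at every smooth point. The zero set of a non-zero holomorphic solution of (H) is characteristic. Indeed, near a smooth point of it we can write $P=h^a$ with $dh\ne0$, and (H) becomes
$$a\,(h\Delta h-\kappa(h,h))=ch^2.$$

Let $J$ be the complex structure of $G_{\mathbb C}$, and put $Z_j=\frac12(X_j-iJX_j)$. Since $X_jr=0$, the numbers $Z_jr$ are purely imaginary. Hence $\partial r$ is nowhere null off $G$.

Zerner's theorem [Hö, §9.4] extends solutions of linear equations across such non-characteristic boundaries. We need an analogue for (H), where the difficulty is the zero set of $P$.

Fix $p\notin G$. Choose holomorphic coordinates $(t,x)\in\mathbb C\times\mathbb C^{m-1}$ centred at $p$ with
$$r-r(p)=\operatorname{Re}t+O(|t|^2+|x|^2).$$
After rescaling $x$ and shrinking the chart, we have:

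- **(i)** $(-s,x)\in T_{r(p)}$ whenever $s>0$ is small and $|x|\le3\sqrt s$;
- **(ii)** for a constant $A$, all null covectors in the chart satisfy $|\xi_t|\le A|\xi_x|$.

Let $P\not\equiv0$ be holomorphic with characteristic zero set. By (ii), $P$ does not vanish identically on any slice $t=\text{const}$. Let $V(s,\rho)$ be the Euclidean $(2m-4)$-volume, with multiplicities, of the zero divisor of $P(-s,\cdot)$ in $\{|x|<\rho\}$.

**Lemma 3.1.** *Let $s_1<s_2$. Suppose $P$ is defined near the set of points $(-s,x)$ with $s_1\le s\le s_2$ and $|x|\le\rho+A(s-s_1)$. Then*
$$V(s_1,\rho)\le V\big(s_2,\rho+A(s_2-s_1)\big).$$

*Proof.* Put $u=\log|P|$. By the Poincaré–Lelong formula [De, Ch. III], $u_{a\bar b}=\nu_a\bar\nu_b\,\sigma$. Here $\sigma$ is a constant multiple of the volume measure of the divisor, and $\nu$ is its unit conormal. Set
$$\tau=\sum_ju_{x_j\bar x_j}=|\nu_x|^2\sigma,\qquad W_j=\nu_t\bar\nu_{x_j}/|\nu_x|^2 .$$
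Then $|W|\le A$ by (ii), and
$$\partial_t\tau=\sum_j\partial_{x_j}u_{t\bar x_j}=\sum_j\partial_{x_j}(W_j\tau).$$
Add the conjugate equation and regard $W$ as a real vector field. With $s=-\operatorname{Re}t$ we obtain
$$\partial_s\tau+\operatorname{div}_x(W\tau)=0.$$

Let $\chi=\psi(|x|-A(s-s_1))$, where $\psi$ is smooth and non-increasing, equals $1$ on $(-\infty,\rho/2]$, and vanishes near $[\rho,\infty)$. Then $\partial_s\chi+W\cdot\nabla_x\chi\ge0$. So the function
$$I(t)=\int u(t,x)\sum_j\chi_{x_j\bar x_j}\,dx$$
satisfies $\partial_sI\ge0$ as a distribution.

The function $I$ is continuous, because $t\mapsto\log|P(t,\cdot)|$ is continuous in $L^1_{\rm loc}$. Hence $I(-s_1)\le I(-s_2)$. By Poincaré–Lelong in the slice, $I(-s)$ is a fixed positive multiple of the integral of $\chi$ over the divisor of $P(-s,\cdot)$. Now let $\psi$ increase to the indicator function of $(-\infty,\rho)$. ∎

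**Corollary 3.2.** *Every non-empty closed characteristic hypersurface $E\subset G_{\mathbb C}$ meets $G$.*

*Proof.* Otherwise let $p\notin G$ minimize $r$ on $E$, and let $P$ be a local equation of $E$ at $p$. For small $s>0$, Lemma 3.1 and (i) give
$$0<V(0,s)\le V(s,(1+A)s)=0,$$
a contradiction. ∎

**Proposition 3.3.** *A real-analytic solution of* (H) *on $G$ extends holomorphically to $G_{\mathbb C}$.*

*Proof.* Let $P\not\equiv0$ be a solution. It extends to some tube. It suffices to show that if $P$ is holomorphic on a tube, then it extends across each boundary point $p$. The boundary is a compact smooth hypersurface, so these extensions then glue on a larger tube.

Use the coordinates above. Put $s_k=4^{-k}$ and $\rho_k=2^{-k}$, with $k$ large.

*Step 1: a density bound.* Let $\Theta_k=V(s_k,\rho_k)/\rho_k^{2m-4}$. For large $k$ we have $\rho_{k+1}+As_k\le\rho_k=2\sqrt{s_{k+1}}$. By (i), Lemma 3.1 applies and gives
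$$V(s_{k+1},\rho_{k+1})\le V(s_k,\rho_{k+1}+As_k).$$
By Lelong's theorem, $V(s,\rho)/\rho^{2m-4}$ is non-decreasing in $\rho$. Therefore
$$\Theta_{k+1}\le(1+2A\,2^{-k})^{2m-4}\,\Theta_k,$$
and $\Theta=\sup_k\Theta_k$ is finite.

*Step 2: a circle far from the zeros.* The hypersurface
$$D_k=\{y:|y|<1,\ P(-s_k,\rho_ky)=0\}$$
has volume at most $\Theta$. Let $\eta<1/10$. By Lelong's lower bound for volume in balls, $D_k\cap\{|y|<3/4\}$ is covered by at most $C\Theta\eta^{-(2m-4)}$ balls of radius $\eta$.

Under the rotations $y\mapsto e^{i\alpha}y$, each concentric ball of radius $2\eta$ sweeps out a set of volume at most $C\eta^{2m-3}$. The total volume swept out is at most $C'\Theta\eta$.

So we can fix $\eta$, independent of $k$, and choose $y_k$ with $|y_k|<1/2$ such that the circle $\{e^{i\alpha}y_k\}$ has distance at least $\eta$ from $D_k$. Put $\Gamma_k=\{e^{i\alpha}\rho_ky_k\}$.

*Step 3: extension.* We use the linear Cauchy–Kovalevskaya theorem in its uniform form [Hö, Theorem 9.4.5]. There is $\delta\in(0,1)$ such that, for $(t_0,x_0)$ near $0$ and small $R$, any holomorphic Cauchy data on $\{t=t_0,\ |x-x_0|<R\}$ give a solution of $\Delta g=c$ on $\{|t-t_0|<\delta R,\ |x-x_0|<\delta R\}$.

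Apply this to $g=\log P$ with $t_0=-s_k$, $x_0\in\Gamma_k$ and $R=\eta\rho_k$. Put $\varepsilon=\delta\eta\rho_k/2$ and expand
$$P=\sum_jP_j(x)(t+s_k)^j.$$
Each $P_j$ is holomorphic on $\{|x|<\rho_k\}$. Cauchy's estimates and compactness give $|P_j|\le C_k\varepsilon^{-j}$ on the closed $\varepsilon$-neighbourhood of $\Gamma_k$.

For $|x|\le\varepsilon$, apply the maximum principle to $\zeta\mapsto P_j(x+\zeta\rho_ky_k)$ on the unit disc. It gives the same bound at $x$. So the series converges on
$$\{|t+s_k|<\varepsilon,\ |x|<\varepsilon\}.$$
For large $k$ we have $\varepsilon>s_k$, so this set contains the segment from $(-s_k,0)$ to $p$. The series therefore extends $P$ across $p$. ∎

## 4. Growth, and the proof of Theorem E

Let $P\not\equiv0$ be an entire solution of (H). Put
$$u=\log|P|^2,\qquad v(z)=\int_Gu(zk)\,dk.$$
The function $v$ is finite, plurisubharmonic and right $G$-invariant. We show that it is Lipschitz and that $u\le v+C$.

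Consider the real operators $D=\sum X_j^2$ and $L=\sum Z_j\bar Z_j$ on $G_{\mathbb C}$. Let $u_\delta=\log(|P|^2+\delta)$. Using $X_j=Z_j+\bar Z_j$ and (H), we compute
$$Du_\delta=\frac{2\operatorname{Re}c\,|P|^2}{|P|^2+\delta}+2\operatorname{Re}E_\delta+2Lu_\delta,\tag{3}$$
where
$$E_\delta=\frac{\delta|P|^2}{(|P|^2+\delta)^2}\,\frac{\kappa(P,P)}{P^2},\qquad Lu_\delta=\frac{\delta\sum|Z_jP|^2}{(|P|^2+\delta)^2}\ge|E_\delta|.$$

In particular $Du_\delta\ge-2|c|$. On each coset $zG$, the operator $D$ is the Laplacian of $G$. Green's formula on $G$, followed by $\delta\to0$, gives
$$u\le v+C.\tag{4}$$

It also follows from (3) that $Du-2\operatorname{Re}c$ is a non-negative measure. Near a smooth point of the characteristic hypersurface $\{P=0\}$, the function $\kappa(P,P)/P^2$ has at most a simple pole, so it is locally integrable. There $E_\delta\to0$ in $L^1_{\rm loc}$ by dominated convergence.

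Thus $Du-2\operatorname{Re}c=2Lu$ off the singular locus of $\{P=0\}$. By Poincaré–Lelong, $Lu$ gives that locus no mass. Hence
$$2Lu\le Du-2\operatorname{Re}c\quad\text{on }G_{\mathbb C}.\tag{5}$$

Let $L_0$ be the analogue of $L$ for the $\mathrm{Ad}$-invariant inner product. It commutes with right translations by $G$. Since $u$ is plurisubharmonic, $L_0u\le CLu$. The average of $Du$ over right translations by $G$ is zero. Averaging (5) therefore gives $L_0v\le C'$.

The Levi form of $v$ is non-negative with bounded trace, so all its entries in a left-invariant frame are bounded. For $X,Y\in\mathfrak g$ we have $Xv=Yv=0$, and so
$$\operatorname{Im}\big[(X-iJX)(Y+iJY)v\big]=X(JY)v=(J[X,Y])v.$$
Since $[\mathfrak g,\mathfrak g]=\mathfrak g$, all left-invariant first derivatives of $v$ are bounded. Thus $v\le C(1+r)$.

By (4), $|P|\le Ce^{Cr}$. Lemma 2.1 now proves Theorem E. ∎

## 5. Proof of Theorem D

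**Algebraicity.** The function $\phi$ is meromorphic on a thin tube $T_\rho$. This tube is Stein and retracts onto $G$, so $H^2(T_\rho;\mathbb Z)=0$. By the solution of the second Cousin problem, $\phi=P/Q$ with $P,Q$ holomorphic and $\{P=Q=0\}$ of codimension at least two.

Since $\Delta\log\phi=0$, the meromorphic functions $\Delta\log P$ and $\Delta\log Q$ coincide. Their common value $h$ is holomorphic off $\{P=Q=0\}$, hence everywhere.

Let $c$ be the mean of $h$ on $G$, and solve $\Delta w=h-c$ on $G$. The solution is real-analytic. Then $e^{-w}P$ and $e^{-w}Q$ solve (H), so they lie in $\mathcal R$. Cancelling common factors, we may assume that $P,Q\in\mathcal R$ are coprime.

**The bi-invariant case.** Let $B$ be the complex bilinear extension of the metric. Identify vector fields with $\mathfrak g_{\mathbb C}$-valued functions by left translation. We use two standard facts, here and in §6.

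- **(G)** If $\kappa(f,f)$ is constant, the integral curves of $\xi=\nabla f$ are geodesics. So they are the curves $z\exp(t\xi(z))$, and $\xi$ is constant along them.
- **(Z)** Let $\xi=\xi_s+\xi_n$ be a Jordan decomposition in $\mathfrak g_{\mathbb C}$. The Zariski closure of $\exp(\mathbb C\xi)$ has Lie algebra $\mathfrak s+\mathbb C\xi_n$. Here $\mathfrak s\ni\xi_s$ is the Lie algebra of an algebraic torus commuting with $\xi_n$. We have $B(\mathfrak s,\xi_n)=B(\xi_n,\xi_n)=0$. The torus is conjugate to the complexification of a torus of $G$, so $B$ is non-degenerate on $\mathfrak s$.

On $U=\{Q\ne0\}\subset G_{\mathbb C}$, put $\xi=\nabla\phi$ and $\Phi_t(z)=z\exp(t\xi(z))$. We have $\operatorname{div}\xi=0$ and $\xi\phi=0$. So by (G), for small $t$ the map $\Phi_t$ preserves the holomorphic Haar form and satisfies
$$P\circ\Phi_t=\phi\cdot(Q\circ\Phi_t).\tag{6}$$
By analytic continuation, both statements hold for all $t\in\mathbb C$. In particular $\Phi_t:U\to G_{\mathbb C}$ is a local biholomorphism.

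By (6), the zero set of $Q\circ\Phi_t$ is $\Phi_t^{-1}\{P=Q=0\}$, which has codimension at least two. It is therefore empty.

Fix $z\in U$, and let $H$ be the Zariski closure of $\exp(\mathbb C\xi(z))$. By (6), $P=\phi(z)Q$ on $zH$. Hence $\xi(z)$ is orthogonal to the Lie algebra of $H$. By (Z), $B(\xi_s,\mathfrak s)=0$, and so $\xi_s=0$.

Thus $\xi(z)$ is nilpotent, and $Q(\Phi_t(z))$ is a polynomial in $t$. It has no zeros, so it is constant. We have proved
$$\kappa(\phi,Q)=0.\tag{7}$$

It follows that $\Delta P=\Delta(\phi Q)=\phi\,\Delta Q$. By coprimality, $\Delta P=\lambda P$ and $\Delta Q=\lambda Q$ for some $\lambda\in\mathcal R$.

Each $Y\in\mathfrak g$ grades the integral domain $\mathcal R$ by the real eigenvalues of $iY$ acting through left translations. The operator $\Delta$ preserves this grading. Comparing highest and lowest degrees in $\Delta Q=\lambda Q$ shows that $\lambda$ is homogeneous of degree zero. As $Y$ is arbitrary, $\lambda$ is constant.

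The same argument applies to $\phi^2=P^2/Q^2$ and shows that $Q^2$ is an eigenfunction. Hence $\kappa(Q,Q)=\mu Q^2$ with $\mu$ constant. By (7), also $\kappa(P,Q)=\mu PQ$ and $\kappa(P,P)=\mu P^2$. ∎

## 6. Proof of Theorem C

In each variable separately, the map (1) is a Hopf map followed by a holomorphic map. So it is a harmonic morphism.

Conversely, let $\phi:G\to\mathbb CP^1$ be a non-constant harmonic morphism. By Theorem D, $\phi=P/Q$ for a coprime eigenfamily $\{P,Q\}\subset\mathcal R$. Since $\phi$ extends holomorphically near $G$, coprimality implies that $P,Q$ have no common zero on $G$. Let $\mathcal E$ be their span.

### Step 1. There are no common zeros on $G_{\mathbb C}$

Put $F=|P|^2+|Q|^2$. Given $z$, let $p=\overline{P(z)}P+\overline{Q(z)}Q$. At $z$,
$$X_jF=2\operatorname{Re}X_jp,\qquad (JX_j)F=-2\operatorname{Im}X_jp,\qquad\sum(X_jp)^2=\mu F^2.$$
So at a critical point of $F|_{zG}$ we have $\sum((JX_j)F)^2=-4\mu F^2$. Taking such a point on $G$ shows that $\mu=-\ell^2$ with $\ell\ge0$.

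For $|Y|=1$, let $f(t)$ be either the minimum or the maximum of $F$ on $\exp(itY)G$. It is locally Lipschitz, and the identity above gives $|f'|\le2\ell f$ almost everywhere. Therefore
$$C^{-1}e^{-2\ell r}\le F\le Ce^{2\ell r}.$$
So $\phi:G_{\mathbb C}\to\mathbb CP^1$ is holomorphic everywhere. By Lemma 2.1, $\mathcal E\subset\mathcal R_\ell$, and in particular $\ell>0$.

### Step 2. The logarithmic derivatives lie in one semisimple orbit

Put $(\cdot,\cdot)=-B$, which is positive definite on $i\mathfrak g$. Let
$$\mathcal Y=\{(z,[q])\in G_{\mathbb C}\times\mathbb P(\mathcal E):q(z)\ne0\}.$$
By Step 1 this is a bundle over $G_{\mathbb C}$ with fibre $\mathbb C$, so it is homotopy equivalent to $G$. Define $\theta:\mathcal Y\to\mathfrak g_{\mathbb C}$ by
$$Xq(z)=(\theta,X)\,q(z)\qquad(X\in\mathfrak g_{\mathbb C}).$$
Then $(\theta,\theta)=\ell^2$.

Fix $(z,[q])$ and write $\theta$ for the value there. By (G), the identities
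$$Xq(za)=(\theta,X)\,q(za)$$
hold for $a\in\exp(\mathbb C\theta)$, hence on the Zariski closure of this group.

In particular $a\mapsto q(za)/q(z)$ is a character of the torus in (Z), with differential $(\theta_s,\cdot)$. Thus $\theta_s$ lies in the real span of the cocharacters of that torus. So $\theta_s=\mathrm{Ad}_hH$ with $h\in G_{\mathbb C}$ and $H\in i\mathfrak t$, where $\mathfrak t$ is a fixed Cartan subalgebra of $\mathfrak g$. By (Z), $(H,H)=\ell^2$.

Put $q_1(g)=q(zhgh^{-1})/q(z)$ and $\theta_1=\mathrm{Ad}_h^{-1}\theta$. Then $q_1\in\mathcal R_\ell$ and
$$q_1(\exp tH)=e^{t\ell^2},\qquad Xq_1(\exp tH)=e^{t\ell^2}(\theta_1,X).$$
Decompose $q_1$ into eigenvectors for the action $f\mapsto f(\exp(tH)\,\cdot)$. The component $q^+$ with eigenvalue $e^{t\ell^2}$ satisfies $q^+(e)=1$ and $Xq^+(e)=(\theta_1,X)$.

All weights of $\mathcal R_\ell$ have length at most $\ell$. By Cauchy–Schwarz, this eigenspace is the single weight space of weight $(H,\cdot)$. Root vectors in the centralizer $\mathfrak l$ of $H$ preserve the eigenspace and shift weights, so they annihilate it. Thus $(\theta_1,X)=(H,X)$ for all $X\in\mathfrak l$. Since $\theta_1\in\mathfrak l$ and the form is non-degenerate on $\mathfrak l$, we get $\theta_1=H$.

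So $\theta$ is always semisimple, and it is conjugate to the dual of one of finitely many weights. Since $\mathcal Y$ is connected, $\theta$ takes values in a single semisimple adjoint orbit $\mathcal O$.

### Step 3. Invariance along centralizers

Let $L_\theta\subset G_{\mathbb C}$ be the centralizer of $\theta$, with Lie algebra $\mathfrak l_\theta$. It is connected and reductive, and $T_\theta\mathcal O=\mathfrak l_\theta^\perp$.

**Claim.** *If $\theta=\theta(z,[q])$ and $l\in L_\theta$, then*
$$\theta(zl,[q])=\theta,\qquad (P,Q)(zl)=\chi(l)\,(P,Q)(z),\tag{8}$$
*where $\chi$ is a character of $L_\theta$ with differential $(\theta,\cdot)$.*

Fix $q$. Since $d\log q$ is closed,
$$(X'\theta,X)-(X\theta,X')=(\theta,[X',X])\qquad(X,X'\in\mathfrak g_{\mathbb C}).$$
Suppose $X\in\mathfrak l_\theta$ at a given point. The right side vanishes there. So does the first term, because $X'\theta\in T_\theta\mathcal O$. Hence $X\theta=0$ at that point.

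Next take $0\ne q'\in\mathcal E$ vanishing at that point. The line $s\mapsto\theta(z,[q+sq'])$ lies in $\mathcal O$, and its direction is dual to $dq'/q$. Hence $Xq'=0$ there, that is, $d\phi(X)=0$.

Now fix $X\in\mathfrak l_{\theta(z)}$. Consider the vector field whose value at $z'$ is the orthogonal projection of $X$ to $\mathfrak l_{\theta(z')}$. Both $\theta$ and $\phi$ are constant along its integral curves. Its integral curve through $z$ is therefore $z\exp tX$, and along it $q=e^{t(\theta,X)}q(z)$. This proves (8) near the identity, and analytic continuation proves it on $L_\theta$.

### Step 4. Only $SU(2)$ factors occur

Write $G=\prod G_i$ with $G_i$ simple. Correspondingly, $\theta=(\theta_i)$ and $\mathcal O=\prod\mathcal O_i$. If $\mathcal O_i=\{0\}$, then $\phi$ does not depend on $g_i$.

Suppose $\mathcal O_i\ne\{0\}$. We show that $G_i$ has rank one. For this step, restrict everything to that factor and drop the index. Formula (8) still holds, and $\chi$ is non-trivial. Cohomology has real coefficients, so
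$$H^1(\mathcal Y)=H^2(\mathcal Y)=0,\qquad\dim H^3(\mathcal Y)=1.$$

The map
$$G_{\mathbb C}\times\mathcal O\times\mathbb P(\mathcal E)\to\mathcal O\times\mathcal O\times\mathbb P(\mathcal E),\qquad(z,\theta,[q])\mapsto(\mathrm{Ad}_z\theta,\theta,[q])$$
is a fibre bundle with fibres $zL_\theta$. By (8), the graph of $\theta$ is a union of fibres. We obtain a fibre bundle
$$L\to\mathcal Y\to\mathcal W,\qquad L\cong L_\theta.$$
The base $\mathcal W$ is simply connected, and $\phi$ descends to it.

Let $u\in H^2(\mathcal W)$ be the pull-back of the generator of $H^2(\mathbb CP^1)$. Clearly $u\cup u=0$. We claim that $u\ne0$.

Otherwise the integral class vanishes too, as $\mathcal W$ is simply connected. Then $\phi$ lifts to a continuous map $\tilde\phi:\mathcal W\to\mathbb C^2\setminus0$. So $(P,Q)=f\tilde\phi$ for some $f:\mathcal Y\to\mathbb C^*$. On a fibre, $f$ is a constant multiple of $\chi$, so $f$ is non-trivial on $\pi_1$. This is impossible, since $\mathcal Y$ is simply connected.

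Consider the Serre spectral sequence of the bundle. The differential $d_2:H^1(L)\to H^2(\mathcal W)$ is an isomorphism. As $H^2(L)=\bigwedge^2H^1(L)$, it follows that
$$E_\infty^{2,1}=E_3^{2,1}\cong K:=\ker\big(\mathrm{Sym}^2H^2(\mathcal W)\to H^4(\mathcal W)\big).$$
Now $K$ contains the non-zero symmetric tensor $u^2$, and $\dim H^3(\mathcal Y)=1$. Hence
$$K=\mathbb Ru^2,\qquad E_\infty^{0,3}=0.$$

The second equality says that $H^3(G_{\mathbb C})\to H^3(L)$ is zero. The Cartan $3$-form restricts to a non-zero bi-invariant form, and so to a non-zero class, on every non-abelian compact connected subgroup. Therefore $L$ is a maximal torus $T_{\mathbb C}$.

The principal $T_{\mathbb C}$-bundle $\mathcal Y\to\mathcal W$ is the difference of the pull-backs of $G_{\mathbb C}\to\mathcal O$ under the two projections $\mathcal W\to\mathcal O$. Let $\alpha,\beta:\mathfrak t^*\to H^2(\mathcal W)$ be the Chern class maps of these pull-backs. Then $\alpha-\beta=\pm d_2$ is an isomorphism.

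Let $e_j$ be an orthonormal basis of $\mathfrak t^*$. By Borel's description of $H^*(G/T)$, the Weyl invariant $\sum e_j^2$ maps to zero in $H^4(\mathcal O)$. Thus $\sum\alpha(e_j)^2$ and $\sum\beta(e_j)^2$ lie in $K=\mathbb Ru^2$.

A sum of squares of real vectors is a multiple of $u^2$ only if each vector is a multiple of $u$. So $\alpha-\beta$ has rank one, and $\dim\mathfrak t=1$.

### Step 5. Products of copies of $SU(2)$

We may now assume that $G=SU(2)^k$ and that every $\mathcal O_i$ is non-zero. Call a subset of $G_{\mathbb C}$ obtained by fixing all variables but $g_i$ an *$i$-slice*. The map $\phi$ is non-constant on each slice. Otherwise some $q\in\mathcal E$ would be nowhere zero on the slice, hence constant, and this would give $\theta_i=0$.

*Axes.* Take a point $z$ where the partial differential $d_i\phi$ is non-zero. As $q$ varies, the vectors $\theta_i(z,[q])$ fill an affine line in the quadric $\mathcal O_i$, with direction dual to $d_i\phi$. This direction is therefore null. So $\ker d_i\phi$ is the Lie algebra of the Borel subgroup $B_v$ fixing some $v\in\mathbb CP^1$.

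By (8), the multiples of these vectors $\theta_i$ lie in $\ker d_i\phi$, and they are dense in it. Again by (8), $\phi$ is constant on the coset
$$z_iB_v=\{g:gv=w\},\qquad w=z_iv.$$

Move $z$ in a small disc in the slice on which $\phi$ is injective. The corresponding cosets are pairwise disjoint. Since $SL_2(\mathbb C)$ is $2$-transitive on $\mathbb CP^1$, any two of them have the same $v$ or the same $w$. As $v$ and $w$ are holomorphic on the disc, one of them is constant.

So on the slice, $\phi$ is right-invariant or left-invariant under a Borel subgroup. It cannot be both, since $B_w\times B_v$ has an open orbit. The subgroup is unique, since two distinct Borel subgroups generate $SL_2(\mathbb C)$. Both alternatives are closed conditions on the remaining variables, so the same one holds on all $i$-slices.

After inverting some variables, $\phi$ therefore depends on each $g_i$ only through $g_iv_i$. We call $v_i$ the *axis* of $g_i$. It is a holomorphic $\mathbb CP^1$-valued function of the other variables.

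*The axes are harmonic morphisms.* Let $j\ne i$. The axis $v_j$ is one of the two eigenlines of $\theta_j$. By (8), $\theta_j$ is constant along $z\exp(t\theta_i)$, and hence so is $v_j$. It follows that $v_j$ also depends on $g_i$ only through $g_iv_i$. So $v_j$ is a harmonic morphism in each variable separately, and hence on $SU(2)^{k-1}$.

*Induction on $k$.* For $k=1$ we have $\phi=R_0(g_1v_1)$, as required.

Let $k\ge2$. We claim that there are indices $a\ne b$ such that $v_a$ is constant and $v_b=R(g_av_a)$ for a rational map $R$, possibly constant. This is clear if all the axes are constant.

Otherwise some non-constant $v_j$ has the form (1), by induction. By the uniqueness above, no inverses occur in this expression, and its axes are those of $\phi$. Let $g_a$ be its last variable. Let $g_b$ be the preceding variable, or put $b=j$ if there is none. This proves the claim.

Now $\phi=\Psi(g_av_a,g_bv_b;g')$, where $g'$ denotes the remaining variables and $\Psi$ is holomorphic. A holomorphic map $\mathbb CP^1\times\mathbb CP^1\to\mathbb CP^1$ of bidegree $(d,e)$ has $de=0$. Since $\Psi$ is non-constant in its second argument, it does not depend on the first. Thus
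$$\phi=\Psi\big(g_bR(g_av_a);g'\big),$$
and $R$ is non-constant.

The restriction of $\phi$ to $g_a=e$ is a harmonic morphism in each variable, so it has the form (1) by induction. In it $g_b$ has constant axis, so $g_b$ is the last variable. Replacing $o$ by $R(g_av_a)$ expresses $\phi$ in the form (1). ∎

## 7. Proofs of Theorems B and A

**Proof of Theorem B.** By §2 we may assume that $M=G$ and that $N$ is compact and simply connected. We must show that $\Lambda$ is constant.

Let $\Lambda_0$ be the mean of $\Lambda$, and let $w$ be a real solution of $\Delta w=\Lambda-\Lambda_0$. It is real-analytic. It suffices to show that $w$ is constant.

*Pulling back highest weight vectors.* Write $N=G'/K'$, with the metric induced by a bi-invariant metric on the compact semisimple group $G'$. Let $V\subset C^\infty(N,\mathbb C)$ be an irreducible submodule with highest weight $\omega\ne0$. Put
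$$a=|\omega|^2>0,\qquad b=2\langle\omega,\varrho\rangle>0,$$
where $\varrho$ is half the sum of the positive roots.

Let $f\in V$ be a highest weight vector for any Borel subalgebra. By the Casimir formula, $\Delta f^j=-(aj^2+bj)f^j$. Taking $j=1,2$ gives
$$\kappa(f,f)=-af^2,\qquad\Delta\log f=-b.\tag{9}$$
This observation appears in [GM, Lemma 6.1], where it is credited to Riedler.

By (2) and (9), the function $P_f=e^{bw}\,f\circ\phi$ solves (H) with $c=-b\Lambda_0$. By Theorem E, $P_f\in\mathcal R$. By linearity this holds for all $f\in V$.

Choose an $L^2$-orthogonal basis $f_i$ of $V$ with equal norms, scaled so that $\sum|f_i|^2=1$. Write $P_i=P_{f_i}$, and let $P_i^*\in\mathcal R$ be the function equal to $\overline{P_i}$ on $G$. Then
$$R_V:=e^{2bw}=\sum P_iP_i^*\in\mathcal R.$$
In particular, $dw$ and $\Lambda$ extend rationally to $G_{\mathbb C}$.

*The poles of $dw$.* Suppose $w$ is not constant. Then $R_V$ is not a unit of $\mathcal R$, so it vanishes on an irreducible hypersurface $E\subset G_{\mathbb C}$. Since $R_V>0$ on $G$, Corollary 3.2 shows that $E$ is not characteristic.

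Work near a general point of $E$, with local equation $h$, so that $\kappa(h,h)\ne0$. There $dw-s\,dh/h$ is holomorphic for a constant $s>0$. Both $E$ and $s$ are determined by $w$, so they serve for every $V$. We have
$$\operatorname{ord}_ER_V=2bs,\qquad\Lambda=\Lambda_0+\Delta w=-s\,\frac{\kappa(h,h)}{h^2}+O(h^{-1}).\tag{10}$$

For a highest weight vector $f$, the zero set of $P_f$ is characteristic, so it does not contain $E$. By (2) and (9),
$$\kappa(\log P_f-bw,\ \log P_f-bw)=-a\Lambda.$$
Comparing double poles along $E$ gives $b^2s^2=as$. Thus, for every $V$,
$$\sqrt a=\sqrt s\;b,\qquad\operatorname{ord}_ER_V=2a/b.\tag{11}$$

*Higher rank.* The highest weights occurring in $C^\infty(N,\mathbb C)$ are closed under addition. By the Cartan–Helgason theorem, they span a space of dimension $\operatorname{rank}N$. Now $b$ is additive in $\omega$, whereas $\sqrt a=|\omega|$ is strictly subadditive on non-proportional weights. So (11) forces $N$ to have rank one.

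*Rank one.* The eigenvalues of $N$ are proportional to $j(j+\beta)$, $j\geq0$, with $\beta$ as follows.

| $N$ | $S^n$ | $\mathbb CP^d$ | $\mathbb HP^d$ | $\mathbb OP^2$ |
|---|---|---|---|---|
| $\beta$ | $n-1$ | $d$ | $2d+1$ | $11$ |

Let $V$ be the first non-trivial eigenspace, so that $b/a=\beta$. Since $\dim N\ge3$, we have $\beta\ge2$. The positive integer $\operatorname{ord}_ER_V=2/\beta$ must therefore equal $1$. So we may take $h=R_V$, and $s=1/(2b)$.

From $\sum|f_i|^2=1$ we get $\sum\kappa(f_i,\bar f_i)=a+b$. Since $P_i=h^{1/2}f_i\circ\phi$ on $G$, it follows that
$$\sum_i\kappa(P_i,P_i^*)=\frac{\kappa(h,h)}{4h}+(a+b)\,h\,\Lambda.$$
This is an identity of rational functions, and its left side is regular. By (10), its right side equals
$$\Big(\frac14-\frac{a+b}{2b}\Big)\frac{\kappa(h,h)}{h}+O(1).$$
The coefficient in parentheses is negative, so the right side has a pole along $E$. This contradiction shows that $w$ is constant.

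Hence $\Lambda$ is constant. After rescaling $N$, the map $\phi$ is a harmonic Riemannian submersion, so its fibres are minimal. ∎

**Proof of Theorem A.** Let $n\ge3$. By Theorem B, $\phi$ is a Riemannian submersion up to scale. Its fibres are connected, because the target is simply connected. By Gromoll–Grove [GG] and Wilking [Wi], a non-constant Riemannian submersion of a round sphere with connected fibres of positive dimension is metrically congruent to a Hopf fibration.

Let $n=2$, so that the target is $\mathbb CP^1$ by §2. If $m\ge4$, the group $\mathrm{Spin}(m+1)$ is simple of rank at least two. Composing $\phi$ with the projection $\mathrm{Spin}(m+1)\to S^m$ then contradicts Theorem C. So $m=3$, and Theorem C for $SU(2)=S^3$ gives $\phi(g)=R_0(g^{\pm1}o)$. ∎
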